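\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\tO}{\widetilde O}

\begin{document}

\title[Quasilinear complexity]{Quasilinear complexity of the word problem\\ in automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The word problem in the automorphism group of a free group $F_k$ is solvable in polynomial time by a theorem of Schleimer, but no subquadratic algorithm was known for $k\ge 3$. We give a randomized algorithm that never errs and whose expected running time on every input word of length $n$ is $O(n\log^C n)$, where $C$ is an absolute constant. The same bound holds for $\Out(F_k)$ and for free-by-cyclic and free-by-free groups. The proof rests on a restriction on cancellation in a sequence of Nielsen moves: outside a bounded number of ranges of scales, only a bounded number of patterns can occur.
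\end{abstract}

\maketitle

\section{Introduction}

A product of $n$ generators of $\Aut(F_k)$ can take a letter to a word whose length is exponential in $n$. For this reason it was for some time unknown whether the word problem in $\Aut(F_k)$ has a polynomial time solution \cite[Problem (C1)]{BMS}. Schleimer \cite{Schleimer} found one, and also treated $\Out(F_k)$ and free-by-cyclic groups. He used the algorithms of Plandowski \cite{Plandowski} and Lohrey \cite{Lohrey} for compressed words.

The next question is whether one can get below quadratic time. Schleimer's algorithm records about $n$ positions in long words, and each may require about $n$ bits. Data structures for dynamic strings \cite{MSU}, \cite{GKKLS} spend on each operation a number of steps at least proportional to the logarithm of the length, which again gives a quadratic total. If errors are allowed, one can evaluate the words in $SL_2(\Z/p)$ for a random prime $p$, following \cite{LZ}. The usual error estimate needs $p$ to have about $n$ bits, so this is no faster.

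For mapping class groups the corresponding question was asked by Farb \cite[Question 3.1]{Farb}, and Bell and Schleimer \cite{BS} answered it with an $O(n\log^3 n)$ algorithm. Earlier, Olshanskii and Shpilrain \cite{OS} had obtained the bound $O(n\log^2n)$ for groups of matrices over $\Q$. Neither result reaches $\Aut(F_k)$ for $k\ge3$. The first depends on curves on surfaces, and the second does not apply because $\Aut(F_k)$ is not linear \cite{FP}. Moreover, the Dehn functions of $\Aut(F_k)$ and $\Out(F_k)$ are exponential \cite{BV}, \cite{HM}, so these groups are not automatic. To our knowledge, no subquadratic algorithm for them was known, even a randomized one that is allowed to err.

Our model of computation is a random access machine with words of $O(\log n)$ bits and a source of random bits. Logarithms have base 2. We write $\tO(f)$ for $O(f\log^C n)$, where $C$ is an absolute constant that we do not try to optimize. The implied factor may depend on the group and its generators. We say that a problem is solvable in {\it quasilinear expected time} if some algorithm always gives the correct answer and has expected running time $\tO(n)$ on every input of length $n$. The expectation is over the random bits only, so this is a worst-case bound with respect to the input.

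All free groups below have finite rank. Our results are as follows.

\begin{itemize}
\item[1.] The word problem in $\Aut(F_k)$ is solvable in quasilinear expected time. See Section \ref{aut}.
\medskip
\item[2.] The same is true of the word problem in $\Out(F_k)$. See Section \ref{out}.
\medskip
\item[3.] The same is true of the word problem in every free-by-cyclic group and every free-by-free group. See Section \ref{out}.
\end{itemize}

The algorithms of \cite{BS} and \cite{OS} are deterministic and run on Turing machines. We do not claim either property for ours; see Section \ref{problems}.

\subsection{Cheap steps vs. expensive steps}

We combine two devices that have analogues in \cite{OS}. The first is to evaluate a long composition by repeated halving. The second is to run a fast test that either gives the correct answer or gives up, to fall back on a slow procedure in the latter case, and to prove by counting that this case is rare. In \cite{OS} one counts input words. Here we count the steps of a single computation, and so obtain a bound for every input.

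A word of exponential length will be described on $n$ levels, one for each scale. Multiplying two words means passing through all the levels. We halve the set of levels repeatedly, and on each of the resulting intervals we first try to guess the outcome from earlier multiplications and to verify the guess. Only if this fails do we go into the two halves. Section \ref{cancellation} contains the group-theoretic reason why guesses rarely fail. Section \ref{encoding} constructs the levels and does the counting.

Storing the results of a dyadic recursion for reuse goes back at least to Gosper \cite{Gosper}, and reducing a product by comparing prefixes of compressed words is due to Lohrey \cite{Lohrey}. Other borrowed ideas are credited where they appear.

\section{Cancellation in a sequence of Nielsen moves}\label{cancellation}

Fix $k\ge2$ and let $F=F_k$ have basis $a_1,\dots,a_k$. We identify elements of $F$ with reduced words and with vertices of the Cayley tree. The sign $\equiv$ denotes graphical equality.

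Every automorphism of $F$ is a product of automorphisms $a_i\mapsto a_i^{-1}$ and $a_i\mapsto a_ia_j$ $(i\ne j)$ that fix the other generators. We rewrite the input, in linear time, as such a product $\nu_1\cdots\nu_n$. By adding identity factors, we may assume that $n$ is a power of 2 and is large compared with $k$.

Put $x_i=\nu_1\cdots\nu_t(a_i)$. The passage from $t$ to $t+1$ is a {\it move}. It does nothing, inverts some $x_i$, or replaces $x_i$ by $x_ix_j$. In the last case, consider the vertices $1$, $x_i^{-1}$, $x_j$ and the words $\ell_0,\ell_1,\ell_2$ read from their median to these three vertices. We call these words the {\it legs} of the move. Thus
\begin{equation}\label{legs}
x_i\equiv\ell_1^{-1}\ell_0,\qquad x_j\equiv\ell_0^{-1}\ell_2,
\end{equation}
and the reduced form of $x_ix_j$ is $\ell_1^{-1}\ell_2$. The goal of this section is the following statement.

\begin{proposition}\label{patterns}
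There is a constant $c=c(k)$ such that for any $T\ge1$ consecutive moves there is a union $\Delta$ of at most $4k$ intervals of the form $[a,2^{cT}a]$, $a\ge1$, with the following property. Let $\varepsilon\ge1$ and $\lambda\ge2^{cT}n\varepsilon$ be integers such that $\Delta$ is disjoint from $[\varepsilon,\lambda]$. Then there is a set $\Xi$ of at most $6k-3$ words, each of length at least $\lambda/2$, such that every leg of these moves either has length at most $\varepsilon$ or has the form $u\xi v$ with $\xi\in\Xi$ and $|u|\le2^{cT}\varepsilon$.
\end{proposition}

We begin with a bound on powers. The argument is that of Alibegovi\'c \cite{Alibegovic}.

\begin{lemma}\label{powers}
None of the words $\nu_1\cdots\nu_t(a_i)$ contains a subword $u^e$ with $u$ nonempty and $e>2n+1$.
\end{lemma}

\begin{proof}
Let $\psi$ be an automorphism $a_i\mapsto a_ia_j^{-1}$. When $\psi$ is applied to a reduced word, only letters $a_j^{\pm1}$ cancel, and each maximal power of $a_j$ gains or loses at most one letter at each end. Hence, if $UV$ is reduced, at most one pair of letters cancels between $\psi(U)$ and $\psi(V)$.

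Suppose $w$ contains $u^e$ with $e\ge3$, and write $\psi(u)\equiv gvg^{-1}$ with $v$ cyclically reduced. Then $\psi(w)$ contains $gv^eg^{-1}$ without its first and last letters, so it contains $v^{e-2}$. Inverting a generator preserves exponents. The claim follows, since applying $\nu_1^{-1},\dots,\nu_t^{-1}$ in turn takes our word to a letter.
\end{proof}

Now fix $T$ consecutive moves, let $x_1,\dots,x_k$ be the basis before the first of them, and put $R=2^T$. Write the elements $x_i^{\pm1}$ and the three vertices of each multiplication as reduced words in $x_1,\dots,x_k$. These words have length at most $R$. Let $P\subset F$ be the set of values of all their suffixes, and put
$$M=|P|\le2k+1+2TR,\qquad P_i=\{g\in P: x_ig\in P\}.$$
Each $P_i$ contains $1$ and $x_i^{-1}$. The edges $(g,x_ig)$, $g\in P_i$, form a tree on $P$, so
\begin{equation}\label{tree}
|P_1|+\dots+|P_k|=M-1.
\end{equation}
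For a finite set $S\subset F$, the {\it nodes} of $S$ are the medians of triples of (not necessarily distinct) points of $S$, taken in the Cayley tree for $a_1,\dots,a_k$. The nodes cut the subtree spanned by $S$ into {\it arcs}.

The next lemma interprets lengths as valuations, in the manner of Morgan and Shalen \cite{MS}, and then applies the classical dimension count for algebraic dependence.

\begin{lemma}\label{scales}
Put $m=4k+1$ and $D=(12Rm)^{4k}$. The positive distances between nodes of $P$ are covered by at most $4k$ intervals $[a,2Da]$ with $a\ge1$.
\end{lemma}

\begin{proof}
Choose $2k$ distinct lines $L_a$ through the origin of $\Q^2$, one for each letter $a=a_i^{\pm1}$. Let $\Pi_a$ be the projection onto $L_a$ along $L_{a^{-1}}$. The formula
$$\mu(a)=\zeta\,\Pi_a+\zeta^{-1}\Pi_{a^{-1}}$$
defines a homomorphism $\mu:F\to SL_2(\Q[\zeta^{\pm1}])$. The map $\Pi_a$ takes $L_b$ onto $L_a$ unless $b=a^{-1}$. So for a reduced word $w$ the coefficient of $\zeta^{|w|}$ in $\mu(w)$ is nonzero. Therefore the sum $q(w)$ of the squares of the entries of $\mu(w)$ has degree $2|w|$, where degree means the largest exponent of $\zeta$. If $g,g'\in P$, then $q(g^{-1}g')$ is a polynomial of degree at most $4R$ in the $4k$ entries of $\mu(x_1),\dots,\mu(x_k)$.

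Let $\delta=d(p,p')$ for nodes $p,p'$. There is $g\in P$ with $p'\in[p,g]$, and then $\delta=d(g,p)-d(g,p')$. Two of the three points with median $p$, say $y$ and $z$, satisfy $2d(g,p)=d(g,y)+d(g,z)-d(y,z)$, and similarly for $p'$. Hence $4\delta=\deg f-\deg f'$, where $f$ and $f'$ are nonzero Laurent polynomials given by polynomials of degree at most $12R$ in those $4k$ entries.

Take $m$ such distances $\delta_1,\dots,\delta_m$ and form the $(D+1)^m$ products
$$\prod_{i=1}^m f_i^{\,e_i}(f_i')^{D-e_i},\qquad0\le e_i\le D.$$
They lie in a vector space over $\Q$ of dimension at most $(12RmD+1)^{4k}\le D(D+1)^{4k}$. So they are linearly dependent, and two of them have the same degree in $\zeta$. This gives a nontrivial integer relation $\sum c_i\delta_i=0$ with $|c_i|\le D$. Such a relation is impossible if $\delta_1>0$ and $\delta_{i+1}>2D\delta_i$ for all $i$. Thus a greedy covering of the distances needs fewer than $m$ intervals.
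\end{proof}

The counting below is a finite version of the index argument of Gaboriau and Levitt \cite{GL}.

\medskip
\noindent{\bf Proof of Proposition \ref{patterns}.}
Choose $c$ so that $2^{cT}\ge\max(2D,30MR)$ for all $T$, and let $\Delta$ be obtained from Lemma \ref{scales}. Then any two nodes of $P$ are at distance at most $\varepsilon$ or at least $\lambda$.

Let $S$ be $P$ or one of the $P_i$. Being at distance at most $\varepsilon$ is an equivalence relation on the nodes of $S$. We call its classes {\it clusters}. The {\it directions} at a cluster $\gamma$ are the points of $S$ in $\gamma$ and the arcs leading from $\gamma$ to other clusters, oriented away from $\gamma$. These arcs have length at least $\lambda$. Let $\deg\gamma\ge2$ be the number of directions. Collapsing the clusters and attaching a leaf for each point of $S$ gives a tree with $|S|$ leaves. Hence
\begin{equation}\label{degrees}
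\sum_\gamma(\deg\gamma-2)=|S|-2.
\end{equation}

If $\gamma$ is a cluster of $P_i$, then $\gamma$ and $x_i\gamma$ lie in clusters $\gamma'$ and $\gamma''$ of $P$. Directions at $\gamma$ map injectively to directions at $\gamma'$: a point goes to itself, and an arc goes to the arc of $P$ by which it leaves $\gamma'$. After translation by $x_i$, they map injectively to directions at $\gamma''$ in the same way.

Define a graph $\Gamma$ whose vertices are the clusters of $P$ of degree at least 3. Each cluster $\gamma$ of $P_i$ of degree at least 3 gives an edge from $\gamma'$ to $\gamma''$ labeled $x_i$. Define $\Gamma'$ in the same way, using the directions at these clusters. In either graph at most one edge with a given label leaves a vertex, and at most one enters it. So the natural map $\Gamma'\to\Gamma$ is locally injective. By (\ref{degrees}), $\Gamma'$ has at most $3M$ vertices.

We claim that $\Gamma'$ is a forest. A simple cycle in it spells a nonempty reduced word in the $x_i$, so the composition of the translations along the cycle is an element $g\ne1$. If the directions on the cycle are points, then $g$ fixes a vertex, which is impossible. Suppose they are arcs, and let $e(z)$ denote the point at distance $z$ along an arc $e$. For an edge from $e$ to $e'$ labeled $x_i$, there is $d$ with $|d|\le\varepsilon$ such that
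\begin{equation}\label{shift}
x_ie(z)=e'(z+d)\quad\text{whenever } z,\ z+d\in[0,\lambda].
\end{equation}
Going around the cycle, we get $ge(z)=e(z+d)$ for $3M\varepsilon\le z\le\lambda-3M\varepsilon$, where now $0<|d|\le3M\varepsilon$. Thus the word read along $e$ contains a power with exponent at least $\lambda/(3M\varepsilon)-3>R(2n+2)$. But this word or its inverse is a subword of an element of $P$. Such an element is a concatenation of at most $R$ subwords of the $x_i^{\pm1}$, and this contradicts Lemma \ref{powers}.

For a component $C$ of $\Gamma$, let $d_C$ be the number of components of $\Gamma'$ over $C$. By (\ref{tree}) and (\ref{degrees}),
$$\sum_C\big(d_C-2\chi(C)\big)=\chi(\Gamma')-2\chi(\Gamma)=(M-2)-(M-1-2k)=2k-1.$$
If $C$ is a tree, then each component over $C$ embeds in $C$, so $d_C\ge3$. Otherwise $\chi(C)\le0$. In both cases the summand is at least $d_C/3$. Hence $\Gamma'$ has at most $6k-3$ components.

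In each component consisting of arcs, choose one arc and let $\xi$ be the word read on it between the positions $3M\varepsilon$ and $\lambda-3M\varepsilon$. These words form $\Xi$. By (\ref{shift}), the word $\xi$ is read on every arc of its component, starting at a position at most $6M\varepsilon$.

Finally, the three vertices of a multiplication are reached through three different directions from the cluster containing their median. So this cluster is a vertex of $\Gamma$. Each leg either ends in the cluster or leaves it along an arc after at most $\varepsilon$ letters. In the second case it has the form $u\xi v$ with $|u|\le7M\varepsilon$. $\Box$

\section{Encoding long words}\label{encoding}

From now on we put
$$E=5n,\qquad K=n^5,\qquad\tau=n^8.$$

\subsection{Words of polynomial length}

We need a way to cut a word into blocks by a local rule. We use a variant of Je\.z's recompression \cite{Jez}, with the length restriction of \cite{KRRW}. For similar data structures see \cite{MSU}, \cite{GKKLS}, \cite{KK}.

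Our letters are pairs $(f,i)$, where $f$ is a name and $1\le i\le K$. A {\it range} is a word of the form $(f,i)(f,i+1)\cdots(f,i')$. The letters $a_i^{\pm1}$ and a padding letter $\#$ have pairwise different names.

To parse a word, first divide it into maximal ranges. These are the initial {\it tokens}. Tokens are then merged in rounds, and a new token remembers the tokens it was made of. Every possible token has a {\it label}, chosen independently and uniformly from $\{0,1\}^B$, where $B=65\log n$.

The rounds are grouped into phases $\theta=1,2,4,\dots,n^{10}$. In phase $\theta$ a token is {\it short} if it has at most $\theta$ letters. The phase consists of five repetitions of the following $2B+1$ rounds. In the first round, every maximal run of two or more equal short tokens is merged. Then there is one round for each $i\le B$ and $v\in\{0,1\}$. In it, two adjacent short tokens are merged if the $i$th bit of the left label is $v$ and that of the right label is $1-v$.

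The tokens after phase $\tau$ are the {\it blocks} of the word, and their endpoints are the {\it cuts}.

\begin{lemma}\label{parse}
Assume that distinct tokens occurring in the parses have distinct labels. There is a power of two $\rho$, with $\tau\le\rho=O(\tau\log n)$, such that the following hold.

\noindent{\bf(a)} An interval of length $l$ meets at most $2l/\tau+3$ blocks. A block longer than $2\tau$ is a power of a word of length at most $\tau$.

\noindent{\bf(b)} For a word $U$ without $\#$, whether a position is a cut of $U$ is determined by the $\rho$ letters on each side of it in $\#^\rho U\#^\rho$.

\noindent{\bf(c)} Words of length at most $n^{10}$ can be stored so that equal words get the same integer identifier, and each of the following takes time $\tO(1)$: creating a range, concatenating two words, extracting a subword, finding a longest common prefix or suffix, finding the next cut after a given position, and finding the maximum over a word of integers attached to the names $f$.
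\end{lemma}

\begin{proof}
We show by induction that after phase $\theta$ no two adjacent tokens both have length at most $\theta$. By the preceding phase (or trivially, if $\theta=1$), a short token consists of at most three of the tokens present at the start of the phase. Suppose a boundary separates two short tokens at the end of the phase. In each repetition one of the tokens adjacent to this boundary must grow. Indeed, two unchanged tokens would have been merged, whether they are equal or have different labels. But each side can grow at most twice, and there are five repetitions. This contradiction proves the first part of (a). The second part follows from the rules.

In a round of phase $\theta$, the fate of a boundary is determined by the letters and the earlier boundaries within distance $\theta$ of it. So the boundaries after round $t$ are determined by the letters within a radius $\rho_t$, where $\rho_t=\rho_{t-1}+\theta$. During phase $\theta$ we have $\rho_t=O(\theta\log n)$, and (b) follows.

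For (c), store each token once, in a search tree, together with its length and the required maximum. A run is stored as a token with an exponent. After the last phase a word is a single token, which serves as its identifier. By descending from it, we find the token that covers a given position after a given round.

Let a new word be a concatenation of at most two subwords of stored words. Outside the $\rho_t$-neighborhoods of its ends and of the seam, its boundaries after round $t$ are inherited from the stored words. By the first paragraph, the $(\rho_t+\theta)$-neighborhoods of these points contain $O(\log n)$ boundaries. There are $O(\log^2n)$ rounds, so the tokens that are not inherited can be computed round by round in time $\tO(1)$. Common prefixes and suffixes are found by binary search.
\end{proof}

\subsection{Words of exponential length}\label{levels}

Make a list of words $W_1,\dots,W_N$, where $N=O(n)$. It starts with the $2k$ letters $a_i^{\pm1}$, and each multiplication appends the words $\ell_1^{-1}\ell_2$ and $\ell_2^{-1}\ell_1$. These words are nonempty, have length at most $2^{n+1}$, and contain no powers with exponent greater than $E$.

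A {\it split} is a factorization $W\equiv XCY$ of a listed word with $|C|\le3$. Each $W_j$ has a {\it defining split}, in which $X$ is empty or a prefix of an earlier word, and $Y$ is empty or a suffix of an earlier word. For the first $2k$ words, $X$ and $Y$ are empty. For the others, $C$ is empty and $X^{-1}$ and $Y$ are the two legs. The {\it main splits} are the defining splits of the first $2k$ words and, for each multiplication, the six splits $\ell_p^{-1}\cdot\ell_q$ with $p\ne q$. The list and the main splits depend only on the input.

For $0\le h\le n+1$ we shall define a word $W^{(h)}$ of {\it level} $h$ and, for every split of $W$, a factorization
$$W^{(h)}\equiv X^{(h)}H_hY^{(h)}.$$
The word $H_h$ is the {\it core}. At level 0 this is the split itself. The words $W^{(h)}$ are used in the proofs, but the algorithm will compute only small parts of them.

Suppose level $h$ is defined. Choose an integer $r=r_h$ uniformly in $(2\rho,3\rho]$, independently of all other choices, and form the {\it padded word} $\#^rW^{(h)}\#^r$. A {\it window} is a block of $W^{(h)}$ together with the $r$ letters on each side of it in the padded word. Consecutive windows overlap in $2r$ letters. By Lemma \ref{parse}(b), the windows contained in a subword of a padded word are determined by that subword alone.

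Each window will be given a {\it code}, which is a nonempty range. Equal windows get equal codes, and codes of different windows have no letter in common. The word $W^{(h+1)}$ is the concatenation of the codes of the windows of $W^{(h)}$. The windows contained in $\#^rX^{(h)}$ give $X^{(h+1)}$, those contained in $Y^{(h)}\#^r$ give $Y^{(h+1)}$, and the remaining ones give the nonempty word $H_{h+1}$. By induction, $X^{(h)}$ depends only on $X$ and $Y^{(h)}$ only on $Y$. Also $W^{(h+1)}$ and $W^{(h)}$ determine each other.

If $G$ is a concatenation of codes of consecutive windows, let $\ex(G)$ be the union of these windows. It is determined by $G$. We have
\begin{equation}\label{expand}
\ex(H_{h+1})\equiv\alpha_hH_h\beta_h
\end{equation}
for words $\alpha_h$ and $\beta_h$ that we call the left and right {\it contexts}. The word $\alpha_h$ is the suffix of $\#^rX^{(h)}$ that begins with the last $2r$ letters of the last window contained there. If there is no such window, it is all of $\#^rX^{(h)}$. So $\alpha_h$ depends only on $X$, and likewise $\beta_h$ only on $Y$. The sequences $(\alpha_h)$ and $(\beta_h)$, $0\le h<n$, are the {\it left} and {\it right columns} of the split, and together they form its {\it column}.

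Call $\alpha_h$ {\it clean} if the first window of $H_{h+1}$ ends more than $K$ letters after the end of $\alpha_h$. Equivalently, there is no cut at the positions in $(r,|\alpha_h|-r+K]$ of $\alpha_h$. Since $r-K\ge\rho$, this is a property of the word $\alpha_h$ alone, and it can be tested in time $\tO(1)$. Clean right contexts are defined symmetrically.

\begin{lemma}\label{clean}
Let $\alpha$ and $\beta$ be clean left and right contexts of level $h$, possibly of different splits. Suppose that the union of some consecutive windows of $W^{(h)}$ is $\alpha G\beta$, where $|G|\le K$. Then each of these windows contains $G$ and a letter on each side of it. All earlier windows lie to the left of $G$, and all later ones lie to the right.
\end{lemma}

\begin{proof}
The first of the given windows begins where $\alpha$ begins and, by cleanness, ends after $G$. The symmetric statement holds for the last one, and the first claim follows. If $\alpha$ begins with $\#^r$, there is no earlier window. Otherwise $|\alpha|\ge2r$, and the preceding window ends $2r$ letters after the beginning of $\alpha$. Later windows are treated in the same way.
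\end{proof}

We now assign the codes. Put $\kappa=14\rho/\tau+3=O(\log n)$. Assume inductively that the cores of level $h$ have length at most $K$ and that the words $W^{(h)}$ contain no powers with exponent greater than $E$. Then blocks have length at most $E\tau$. The blocks contributing to $H_{h+1}$ meet an interval of length $2r+K\le7\rho$, so there are at most $\kappa$ of them.

A letter or a window of a given level is {\it born at} $j$ if $W_j$ is the first listed word in which it occurs at that level. Write $H_h(j)$, $\alpha_h(j)$, $\beta_h(j)$ for the core and contexts of the defining split of $W_j$. A letter of level $h$ born at $j$ occurs in $W_j^{(h)}$ only inside $H_h(j)$. We treat $j=1,\dots,N$ in turn, and denote by $b$ the length of the block of a window.

\medskip
\noindent{\bf 1.} Suppose that $H_h(j)$ contains a letter born at $j$ and that $\alpha_h(j)$ and $\beta_h(j)$ are clean. By Lemma \ref{clean}, every window of $H_{h+1}(j)$ contains $H_h(j)$, and so is born at $j$. These windows are distinct, because the first letter born at $j$ has different positions in them. Let $Z_{j,h+1}$ be the range with the new name $(j,h+1)$, starting from 1, of length
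\begin{equation}\label{length}
\left\lceil\frac{|\alpha_h(j)|+|\beta_h(j)|-2r}{K}\right\rceil+\kappa+1.
\end{equation}
Divide it among these windows from left to right. Each but the last gets $\lceil b/K\rceil$ letters, and the last gets the rest. Thus $H_{h+1}(j)\equiv Z_{j,h+1}$.

\medskip
\noindent{\bf 2.} Otherwise, each window $w$ born at $j$ gets the code $(w,1)\cdots(w,\lceil b/K\rceil)$.
\medskip

The purpose of the first rule is that $Z_{j,h+1}$ can be written down without computing anything at lower levels.

Under the first rule the blocks have total length $|\alpha_h(j)|+|H_h(j)|+|\beta_h(j)|-2r$. So (\ref{length}) exceeds $\sum\lceil b/K\rceil$ by a number between $0$ and $\kappa+1$. Under either rule, therefore,
\begin{equation}\label{code}
b/K\le\text{length of the code}\le b/K+\kappa+2.
\end{equation}
Codes have length $O(n^4)$, so any $\kappa$ codes have total length at most $K$. In particular $|H_{h+1}|\le K$.

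To complete the induction, map the first letter of each code to the corresponding block and erase all other letters. This takes $W^{(h+1)}$ to $W^{(h)}$. If $u^e$, with $e\ge2$ and $u$ nonempty, occurs in $W^{(h+1)}$, then $u$ contains the first letter of a code, since the letters within a code are distinct. So the image of $u$ is nonempty, and $e\le E$.

Let $b_j$ be the lowest level at which a letter is born at $j$, or $\infty$ if there is none. If the column of the defining split of $W_j$ is clean, then
\begin{equation}\label{fresh}
H_h(j)\equiv Z_{j,h}\qquad(b_j<h\le n).
\end{equation}

So far we have assumed that labels are distinct. Precisely, call the labels {\it admissible} if at each level distinct tokens have distinct labels in the parses of all subwords of length at most $n^{10}$ of the words $\cdots\#\#W_j^{(h)}\#\#\cdots$. By locality, this also covers the short tokens of the whole words $W_j^{(h)}$ up to phase $\tau$.

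Call a split {\it good} if at no level $h\le n$ does a window begin or end within distance $K$ of the core $H_h$. In a good split, every window of $H_{h+1}$ contains $H_h$ and more than $K$ letters on each side of it. In particular all contexts are clean. We call the random choices {\it successful} if the labels are admissible and all main splits are good.

\begin{lemma}\label{probability}
The random choices are successful with probability $1-O(1/n)$.
\end{lemma}

\begin{proof}
Fix successful choices below level $h$. They determine the words and cores of level $h$. Apart from powers of $\#$, a subword first occurs at a place that touches the core of a defining split. So there are $O(n^{21})$ relevant subwords, with $O(n^{31})$ tokens in all. Two of these have the same label with probability $O(n^{62}2^{-B})=O(n^{-3})$.

Now fix distinct labels at level $h$. This determines the cuts, which do not depend on $r_h$. The endpoints of windows are of the form $q\pm r_h$, where $q$ is a cut. For a given split, only the $O(\rho/\tau)$ cuts within distance $3\rho+K$ of the core matter. Each excludes $O(K)$ of the $\rho$ values of $r_h$. So the split fails at level $h$ with probability $O(K/\tau)=O(n^{-3})$. There are $O(n)$ main splits and $n+1$ levels.
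\end{proof}

\subsection{The number of columns}

The next lemma says that level $h$ corresponds to the scale $K^h$. Its mirror image holds for $X$ and the left contexts.

\begin{lemma}\label{scale}
Assume the labels are admissible. Let $XCY$ be a split, and let $1\le s<t\le n$.

\noindent{\bf(a)} If $|Y|\le K^{s-1}$, then $Y^{(h)}$ is empty and $\beta_h\equiv\#^{r_h}$ for $h\ge s$.

\noindent{\bf(b)} If the split is good and $Y\equiv u\xi v$, where $|u|\le K^{s-1}$ and $|\xi|\ge K^{t+2}$, then $\beta_s,\dots,\beta_{t-1}$ are determined by $\xi$.
\end{lemma}

\begin{proof}
We start with (b). Put $\xi_0=\xi$, and let $\xi_{h+1}$ consist of the codes of the windows contained in $\xi_h$. These words are determined by $\xi$. By (\ref{code}),
$$|\xi_{h+1}|\ge\frac{|\xi_h|-2r_h-2E\tau}{K}\ge\frac{|\xi_h|}K-\frac K2.$$
Hence $|\xi_h|\ge|\xi|K^{-h}-K>0$ for $h\le t$. Write $Y^{(h)}\equiv u_h\xi_hv_h$. The word $u_{h+1}$ consists of the codes of the windows that begin in $u_h$. By (\ref{code}) and Lemma \ref{parse}(a),
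$$|u_{h+1}|\le\frac{|u_h|+E\tau}K+(\kappa+2)\Big(\frac{2|u_h|}\tau+3\Big)\le(1+n^{-2})\frac{|u_h|}K+\frac K4.$$
So $|u_h|\le2|u|K^{-h}+K/2$, and $|u_{s-1}|\le K$. Since the split is good, no window begins in $u_{s-1}$. Thus $u_h$ is empty for $s\le h\le t$. For $s\le h<t$ the word $Y^{(h)}$ therefore begins with $\xi_h$, which contains a window. This determines $\beta_h$.

For (a), the same estimate with $u=Y$ gives $|Y^{(s-1)}|\le K$. Then $Y^{(s-1)}\#^r$ is too short to contain a window.
\end{proof}

In particular, $H_n\equiv W^{(n)}$ for every split. Thus a listed word $W$ is determined by the word $W^{(n)}$, which has length at most $K$.

The {\it dyadic intervals} are the set of integers $[0,n)$, its two halves, their halves, and so on. We use them both for levels and for moves. Put $Q=6k-2$.

\begin{lemma}\label{epochs}
Assume the choices are successful. For each dyadic interval $I$ of levels, the sequence of moves can be divided into $e_I$ segments so that the main splits of each segment have at most $Q$ different restrictions of left columns to $I$, and at most $Q$ of right columns. Moreover, $\sum_Ie_I=O(n\log^2n)$.
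\end{lemma}

\begin{proof}
Let $J$ be a dyadic interval of $T$ moves, and let $\Delta$ be given by Proposition \ref{patterns}. Call a level $h$ {\it active} for $J$ if $[K^{h-4T},K^{h+4T}]$ meets $\Delta\cup\{1\}$. There are $O(T)$ active levels.

Suppose that $I=[s,t)$ contains no active level. Then $s>4T$, and $\Delta$ is disjoint from $[\varepsilon,\lambda]$, where $\varepsilon=K^{s-4T}$ and $\lambda=K^{t-1+4T}$. As $n$ is large, we have $2^cn\le K$. Hence
$$\lambda\ge2^{cT}n\varepsilon,\qquad2^{cT}\varepsilon\le K^{s-1},\qquad\lambda/2\ge K^{t+2}.$$
In each main split of $J$, the words $Y$ and $X^{-1}$ are legs. By Proposition \ref{patterns} and Lemma \ref{scale}, there are at most $|\Xi|+1\le Q$ restrictions to $I$ on each side.

Given $I$, start with the interval of all moves, and keep halving any interval of more than one move for which $I$ contains an active level. The resulting segments have the required property, since a single move has only three legs. Each level lies in $O(\log n)$ intervals $I$, so an interval $J$ is halved for $O(|J|\log n)$ choices of $I$. Since $\sum_J|J|=O(n\log n)$, the estimate follows.
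\end{proof}

\subsection{The number of links}

The same contexts may surround many different cores, so one more count is needed. A {\it piece} of level $h\ge1$ is a nonempty concatenation of at most $\kappa$ consecutive codes in some $W_j^{(h)}$. A piece of level 0 is a subword of some $W_j$ of length at most $\kappa$; at this level we treat letters as codes. Cores are pieces, and pieces have length at most $K$.

A {\it link} over $I=[s,t)$ consists of the restriction $\sigma=(\alpha_h,\beta_h)_{h\in I}$ of the column of a main split, together with pieces $G_s,\dots,G_t$ such that
$$\ex(G_{h+1})\equiv\alpha_hG_h\beta_h\qquad(h\in I).$$
A link is determined by $\sigma$ and $G_t$. It is also determined by $\sigma$ and $G_s$, because a word determines the windows it contains. A link is {\it standard} if there is $j$ such that $G_h\equiv Z_{j,h}$ whenever $s<h<t$.

\begin{lemma}\label{links}
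If the choices are successful, then the total number of nonstandard links over all dyadic intervals is $\tO(n)$.
\end{lemma}

\begin{proof}
Fix $I=[s,t)$. By Lemma \ref{epochs}, there are $O(e_I)$ possibilities for $\sigma$. Given a link, take the least $j$ such that $G_t$ occurs in $W_j^{(t)}$. This occurrence meets $H_t(j)$, so for each $j$ there are at most $2\kappa^2$ possibilities for $G_t$. Since the split is good, the occurrence lies in a window of $H_{t+1}(j)$. By the choice of $j$, that window is born at $j$. Thus $b_j\le t+1$. We count three classes of links.

\medskip
\noindent{\bf 1.} {\it Some letter of $\sigma$ is born at $j$.} All letters of $\sigma$ other than $\#$ occur in the words $W_j^{(h)}$. So $j$ is the latest birth among them and is determined by $\sigma$. This class has $O(\kappa^2e_I)$ links.

\medskip
\noindent{\bf 2.} {\it No letter of $\sigma$ is born at $j$, and $b_j<s$.} The occurrence of $G_t$ induces occurrences of all the $G_h$ in the words $W_j^{(h)}$. Since $G_t$ shares a code with $H_t(j)$, the word $\ex(G_t)$ contains $H_{t-1}(j)$. By (\ref{fresh}), all letters of $H_{t-1}(j)$ are born at $j$, so it lies inside $G_{t-1}$. Repeating the argument, we see that $G_h$ contains $H_h(j)$ for $s\le h<t$. By Lemma \ref{clean}, every window of $G_{h+1}$ then contains $H_h(j)$, and so belongs to $H_{h+1}(j)$. Thus $G_h\equiv H_h(j)\equiv Z_{j,h}$ for $s<h<t$, and the link is standard.

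\medskip
\noindent{\bf 3.} {\it We have $s\le b_j\le t+1$.} Let $p_I$ be the number of indices $j$ with this property. The pieces $G_t$ in this class form a set $\mathcal G$ of size at most $2\kappa^2p_I$.

Expand each $G\in\mathcal G$ to level $s$ by repeating the following operation: apply $\ex$, delete the letters $\#$, and complete the first and last codes. Regard the result $\widehat G$ as a sequence of codes. For a link we have $\widehat{G_t}\equiv AG_sA'$, where $A$ depends only on $\sigma$. Indeed, at each step the part to the left of $G_h$ is determined by $\alpha_h$ and the part to the left of $G_{h+1}$. Also, $G_t$ and the location of $G_s$ in $\widehat{G_t}$ determine the link. This is because, by Lemma \ref{clean}, $G_{h+1}$ comes from exactly those windows that contain $G_h$ with a letter on each side.

Form the tree of prefixes of the sequences $\widehat G$, $G\in\mathcal G$, counted with multiplicity. As in \cite{ST}, at each nonleaf vertex choose one outgoing edge used by the most sequences and call it heavy. The other edges are light. A sequence uses at most $\log|\mathcal G|$ light edges. If $G_s$ is read along heavy edges only, it is determined by $A$ and its number of codes. This gives at most $\kappa+1$ links for each $\sigma$. Otherwise $G_s$ contains a light edge, and each light edge of $\widehat{G_t}$ leaves at most $\kappa^2$ locations for $G_s$. So this class has $O(\kappa e_I+\kappa^4p_I\log n)$ links.

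\medskip
Each $b_j$ lies in $O(\log n)$ of the intervals $[s,t+1]$. Hence $\sum_Ip_I=O(n\log n)$, and Lemma \ref{epochs} completes the proof.
\end{proof}

\section{The word problem in $\Aut(F_k)$}\label{aut}

\begin{theorem}\label{main}
For every $k\ge2$, the word problem in $\Aut(F_k)$ is solvable in quasilinear expected time. Within the same time one can determine which prefixes of the input word represent equal automorphisms.
\end{theorem}

The algorithm processes $W_1,\dots,W_N$ in order. For each $j$ it stores the word $W_j^{(n)}$, the column of the defining split, the number $b_j$ and the core $H_{b_j}(j)$. It also keeps a dictionary of the windows coded by the second rule. Words are stored as in Lemma \ref{parse}(c), with the time of birth attached to each name $f$.

A left or right column is stored as a binary tree over the dyadic intervals, and equal subtrees are stored only once. So restrictions of columns can be compared, halved and joined in time $\tO(1)$. The columns of the empty prefix and the empty suffix are clean and are built at the start.

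The algorithm is allowed to {\it give up}, and it does so if it computes a context that is not clean. Thus all stored columns are clean. Until the proof of Theorem \ref{main} we assume that the labels are admissible, but not that the splits are good.

\begin{lemma}\label{lookup}
In time $\tO(1)$ one can find the code containing a given letter of positive level of a processed word, and the window with this code. In the same time one can decide whether a given window occurs in a processed word and, if so, find its code.
\end{lemma}

\begin{proof}
For codes assigned by the second rule, use the dictionary. If $h\ge b_i$, then $H_h(i)$ is either stored or given by (\ref{length}) and (\ref{fresh}). So we can form $\alpha_h(i)H_h(i)\beta_h(i)$, list its at most $\kappa$ windows, and divide $Z_{i,h+1}$ among them. This handles a letter of $Z_{i,h+1}$. If a given window has its code inside some $Z_{i,h+1}$, then $i$ is the latest birth among its letters. So only one value of $i$ needs to be examined.
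\end{proof}

Let $U\equiv XY$ and $V\equiv XY'$ be different processed words with longest common prefix $X$. We use primes for the split of $V$. The two padded words of level $h$ first differ immediately after $\#^rX^{(h)}$. This is clear for $h=0$. If it holds for $h$, then the first windows of $H_{h+1}$ and $H'_{h+1}$ both begin with $\alpha_h$ and differ in the next letter. So their codes begin with different letters, and it holds for $h+1$.

\begin{lemma}\label{locate}
Given the $K$ letters following $\#^rX^{(h)}$ in each of these two padded words, one can in time $\tO(1)$ either compute $H_h$ and $H'_h$, or discover that one of the two splits is not good.
\end{lemma}

\begin{proof}
For $h=0$ the cores are empty. For $h\ge1$, look up the first windows of $H_h$ and $H'_h$. Their longest common prefix is $\alpha_{h-1}$. This gives the position $z$ at which $H_{h-1}$ begins. The windows of $H_h$ are those, from the first one on, that begin before the end of $H_{h-1}$, and this end lies in $[z,z+K]$.

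Read the codes one at a time. Each window shows whether it is the last window of the word and, if it is not, where the next one begins. Continue as long as the next window begins before $z$. If at that point there is no next window, or it begins at $z+K$ or later, we have read exactly $H_h$. Otherwise the split is not good. The core $H'_h$ is found in the same way.
\end{proof}

In the second case of Lemma \ref{locate} the algorithm gives up. We now describe its three recursive procedures. In each of them $I=[s,t)$ is a dyadic interval of levels.

\medskip
\noindent{\bf The procedure Down.} The input is $I$, the restriction $\sigma$ to $I$ of an already computed column of a main split, and a piece $G_t$ of a processed word. The output is the piece $G_s$ of the link with these data, or a report that there is no such link.

\begin{itemize}
\item[1.] If $G_t\equiv Z_{i,t}$, where $b_i<s$ and $\sigma$ is the restriction of the column stored for $W_i$, return $Z_{i,s}$.
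\item[2.] If a link with these data has been recorded, return its piece $G_s$.
\item[3.] If $|I|=1$, compute $\ex(G_t)$ by Lemma \ref{lookup}, and check directly whether it has the form $\alpha_sG_s\beta_s$ with $G_s$ a piece.
\item[4.] Otherwise call Down on the upper half of $I$ and then on the lower half, stopping if either call finds no link. If both succeed, record $(I,\sigma,G_s,G_t)$.
\end{itemize}

\medskip
\noindent{\bf The procedure Up.} This is used when the column of the defining split of the next word $W_j$ is known. The input is $I$, the restriction $\sigma$ of that column, and $G_s=H_s(j)$. The output is $G_t=H_t(j)$.

Steps 1, 2 and 4 are the same as in Down, with the two ends of the link and the two halves of $I$ interchanged. In step 1 we allow $i=j$ once $b_j$ has been found. These steps are correct because $\sigma$ and $G_s$ determine the link.

In step 3, if $b_j\le s$, return $Z_{j,s+1}$. Otherwise list the windows of $\alpha_sG_s\beta_s$ and look them up by Lemma \ref{lookup}. If some are new, enter them in the dictionary, put $b_j=s+1$, and store the resulting core. Return the concatenation of the codes.

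For the first $2k$ words we have $b_j=0$. For the others the level $b_j$ cannot be skipped by steps 1 and 2, since until $b_j$ is found these steps involve only pieces of earlier words.

\medskip
\noindent{\bf The procedure Compare.} For $U$ and $V$ as above, the input is $I$, $H_t$, $H'_t$. The output is $H_s$, $H'_s$ and the triple $(\alpha,\beta,\beta')$ formed by the restrictions to $I$ of the common left column and the two right columns. For each $I$ we keep a queue of at most $Q^3$ triples.

\begin{itemize}
\item[1.] If $|I|=1$, find $\alpha_s$ as the longest common prefix of $\ex(H_t)$ and $\ex(H'_t)$. Find $H_s$ and $H'_s$ by Lemma \ref{locate}, and then $\beta_s$ and $\beta'_s$ by (\ref{expand}). Check that the three contexts are clean, and return.
\item[2.] Otherwise apply the following test to each triple in the queue. Call Down on $(\alpha,\beta)$ and $H_t$, and on $(\alpha,\beta')$ and $H'_t$. Both calls must succeed, giving pieces $G_s$ and $G'_s$. The words $G_s\beta_s$ and $G'_s\beta'_s$ must begin with different letters. Finally, Lemma \ref{locate} applied to these two words must return $G_s$ and $G'_s$. If a triple passes, return it with $G_s$ and $G'_s$.
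\item[3.] If no triple passes, call Compare on the upper half of $I$ and then on the lower half. Join the results and add the triple to the queue, discarding the oldest entry if the queue overflows.
\end{itemize}

\begin{lemma}\label{test}
Unless the algorithm gives up, a triple passes the test in step 2 if and only if it is the correct triple. In that case $G_s\equiv H_s$ and $G'_s\equiv H'_s$. If both splits are good, Compare does not give up.
\end{lemma}

\begin{proof}
The correct triple passes by (\ref{expand}). Conversely, suppose both calls of Down succeed. The cores $H_t$ and $H'_t$ are preceded by the same word, and the two links have the same left contexts. So, by descending induction, the induced occurrences of $G_h$ and $G'_h$ are preceded by the same word.

If $G_s\beta_s$ and $G'_s\beta'_s$ begin with different letters, they therefore begin at the first difference of the padded words of level $s$. They have length at least $r_s>K$, so Lemma \ref{locate} applies and computes the true cores. If these are $G_s$ and $G'_s$, then Lemma \ref{clean} shows, by ascending induction, that $G_h$ and $G'_h$ are the true cores for $s\le h\le t$. Hence the contexts are correct too.

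The last claim holds because Lemma \ref{locate} and the test for cleanness are applied only to data of the two true splits.
\end{proof}

The mirror image of Compare, with its own queues, handles longest common suffixes.

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
Process the first $2k$ words by Up, and keep pointers to the current words $x_i^{\pm1}$. An inversion exchanges two pointers.

For a multiplication, apply Compare over $[0,n)$ to $x_i^{-1}$ and $x_j$. Its input cores are the stored words of level $n$. By (\ref{legs}), it returns the right columns of $\ell_1$ and $\ell_2$. The mirror procedure applied to $x_i$ and $x_j^{-1}$ returns the left columns of $\ell_1^{-1}$ and $\ell_2^{-1}$. We now have the columns of the defining splits of the two new words, and we process them by Up.

Two prefixes of the input represent the same automorphism if and only if the corresponding tuples $(x_1^{(n)},\dots,x_k^{(n)})$ coincide. So it remains to sort the tuples of identifiers.

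To estimate the running time, suppose the choices are successful. Then the algorithm does not give up. Apart from the calls it makes, each call of a procedure takes time $\tO(1)$. So it is enough to count the calls.

Consider Compare. Fix $I$ and one of the $e_I$ segments of Lemma \ref{epochs}. At most $Q^3$ different triples are correct during this segment. By Lemma \ref{test}, step 3 is reached only if the correct triple is missing from the queue, and it then adds that triple. An added triple is not discarded before $Q^3$ further additions. Hence step 3 is reached at most $Q^3$ times in the segment. The same holds for the mirror procedure. The total number of their calls is therefore $O(n+\sum_Ie_I)=\tO(n)$.

It follows that Down and Up are called $\tO(n)$ times from outside their own recursions. Within these recursions, the calls that reach step 4 are of three kinds.

\medskip
\noindent{\bf 1.} Calls that find no link. In each recursion they lie on a single branch, so there are $O(\log n)$ of them per outside call.

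\medskip
\noindent{\bf 2.} Calls that find a nonstandard link. The link is then recorded, so this happens at most once per link. By Lemma \ref{links}, there are $\tO(n)$ such calls.

\medskip
\noindent{\bf 3.} Calls that find a standard link, with $G_h\equiv Z_{j,h}$ for $s<h<t$. Since $Z_{j,h}$ occurs only once in $\ex(Z_{j,h+1})$, the contexts at levels $s<h<t-1$ are those stored for $W_j$. So every subsequent call on a subinterval $[s',t')$ with $s<s'$ and $t'<t$ ends at step 1. The whole recursion below a call of this kind thus contains $O(\log n)$ calls.

\medskip
Altogether there are $\tO(n)$ calls, and the running time is $\tO(n)$.

It remains to deal with unsuccessful choices. Draw the label of a token when the token is first created. Give up if two tokens of one level receive the same label, or if the time bound just obtained is exceeded. Suppose a run ends with an answer. The labels drawn in it are distinct, and $2^B$ far exceeds the number of tokens counted in Lemma \ref{probability}. So they can be extended, level by level and round by round, to admissible labels. The run is the same for the extended labels. Since our proofs of correctness used only admissibility and the cleanness of stored columns, the answer is correct.

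Whenever a run gives up, start again with new random choices. By Lemma \ref{probability}, the expected number of runs is $1+O(1/n)$. $\Box$

\section{The word problem in $\Out(F_k)$ and in extensions of free groups}\label{out}

\begin{theorem}\label{outer}
For every $k\ge2$, the word problem in $\Out(F_k)$ is solvable in quasilinear expected time.
\end{theorem}

\begin{proof}
Lift the input to $\Aut(F)$. We must decide whether the resulting automorphism $\varphi$ is inner. We perform the following test for $i=1$ and for $i=2$.

Put $C_i=a_i$, and $C_j=a_ia_ja_i$ for $j\ne i$. These words form a basis of $F$. By appending a bounded number of moves to the input, we arrange that the final words are $y_j=\varphi(C_j)$. Let $g$ be the longest common prefix of $y_i$ and $y_i^{-1}$. Their longest common suffix is $g^{-1}$. Compare and its mirror image give the left column of $g$ and the right column of $g^{-1}$. Append the $k$ words $gC_jg^{-1}$ to the list, with these factorizations as defining splits, and process them by Up. The test is passed if $y_j\equiv gC_jg^{-1}$ for all $j$.

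If the test is passed, then $\varphi$ is conjugation by $g$. Conversely, let $\varphi$ be conjugation by a reduced word $g_0$. For at least one $i\in\{1,2\}$, the word $g_0$ does not end in $a_i^{\pm1}$. For this $i$ all the words $g_0C_jg_0^{-1}$ are reduced and $g\equiv g_0$, so the test is passed.

The appended words need not be reduced, but the construction of levels does not require this. They have length at most $2^{n+1}$, and by Lemma \ref{powers} their powers have exponent at most $4n+5\le E$. Count the bounded number of new splits among the main splits. For each $I$, this adds $O(1)$ restrictions of columns and $O(1)$ calls of Compare. So all estimates in the proof of Theorem \ref{main} remain valid.
\end{proof}

\begin{corollary}
Let $G$ be a finitely generated group with a normal subgroup $F\cong F_k$, $k\ge2$. If the word problem in $G/F$ is solvable in quasilinear expected time, then so is the word problem in $G$. In particular, this holds for all groups $F_k\rtimes\Z$ and $F_k\rtimes F_m$.
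\end{corollary}

\begin{proof}
The conjugation action and the quotient map give a homomorphism $G\to\Aut(F)\times G/F$. Its kernel is the center of $F$, which is trivial. Now apply Theorem \ref{main}.
\end{proof}

For $k=1$, the groups $\Z\rtimes F_m$ are virtually direct products of free groups, and their word problem is solvable in linear time.

\section{Open problems}\label{problems}

We close with three questions left open by our method.

\begin{itemize}
\item[1.] Is there a deterministic quasilinear algorithm for the word problem in $\Aut(F_k)$, $k\ge3$? Is there one for a multitape Turing machine?

The essential use of randomness above is to keep the ends of windows away from the cores, whose positions are not known in advance.
\medskip

\item[2.] Can the word problem in $\Aut(F_k)$ be solved in linear time, or in time $O(n\log n)$?
\medskip

\item[3.] Is the word problem in every ascending HNN extension of a free group solvable in quasilinear time?

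It is solvable in polynomial time \cite{Schleimer}. Lemma \ref{scales} does not depend on the invertibility of the moves, but Lemma \ref{powers} fails for injective endomorphisms.
\end{itemize}

\end{document}
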